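# The lambda calculus is order-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no non-trivial combinatory algebra has generalized Mal'cev operators, of any length. This settles Plotkin's problem on absolutely unorderable combinatory algebras and Selinger's order-incompleteness problem: every non-trivial combinatory algebra embeds in a non-trivially ordered one, and every consistent λ-theory is the theory of a non-trivially ordered λ-model. The proof uses only fixed points with parameters, so it also applies to PCF and its extensions. We deduce a classification of the idempotent equational theories that are consistent with the λ-calculus. Finally, we show that the ordered model cannot in general be connected.

## 1. Introduction

Ahrens [1] specifies a programming language by constructors and *directed* equations, interprets it in preordered sets, and proves that an initial model exists. Initiality does not tell us whether the direction survives in that model. Over the theory of groups it never does, since a rule $u\to v$ gives
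$$v=uu^{-1}v\ \to\ uv^{-1}v=u .$$
Can the laws of a consistent language with general recursion force this collapse?

For the untyped λ-calculus, this is a problem of Plotkin and Selinger from the mid-1990s. A combinatory algebra or λ-model is *non-trivial* if it has at least two elements. It is *ordered* if it carries a partial order for which application is monotone in both arguments, and *non-trivially ordered* if that order is not equality.

* **Plotkin's problem** [8, 11]. Is there a non-trivial combinatory algebra that embeds in no non-trivially ordered one?
* **The order-incompleteness problem** [11]. Is there a consistent λ-theory that is not the theory of any non-trivially ordered model?

### Previous results

Selinger [11] reduced these problems to the consistency, for some $n$, of *generalized Mal'cev operators*:
$$M_1(x,y,y)=x,\qquad M_i(x,x,y)=M_{i+1}(x,y,y)\ \ (1\le i<n),\qquad M_n(x,x,y)=y. \tag{M$_n$}$$
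These are the Hagemann–Mitschke identities for congruence $(n+1)$-permutability [5].

They were known to be inconsistent with the λ-calculus for $n=1$ (Plotkin and Simpson) and $n=2$ (Plotkin and Selinger); see [11]. To my knowledge, every case $n\ge3$ was open. A fixed-point combinator with
$$Y(\lambda z.fzz)=Y(\lambda x.Y(\lambda y.fxy))$$
would refute all cases [11]. Endrullis, Hendriks, Klop and Polonsky [4] blocked that route by proving that no fixed-point combinator satisfies this equation up to β-conversion.

For restricted classes of orders, Salibra [9] found a λ-theory that is not the exact theory of any ordered model with a least element. Honsell and Plotkin [6] asked whether a finite consistent set of equations can fail to hold in every non-trivial such model. Carraro and Salibra [3] proposed the *subtractive equations* $s(x,x)=0$, $s(x,0)=x$, for particular λ-terms $s$ and $0$, as an example. They also studied a one-point version of (M$_n$). Up to indexing, it reads
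$$H_1(z,z)=0,\qquad H_i(0,z)=H_{i+1}(z,z)\ \ (1\le i<n),\qquad H_n(0,z)=z. \tag{S$_n$}$$

### New results

**Theorem A.** *Let $n\ge1$. No non-trivial combinatory algebra has polynomial operations satisfying* (M$_n$), *or satisfying* (S$_n$) *for some element $0$. The same holds for every clone with fixed points (Section 2) on a set with at least two elements.*

Call a poset $P$ a *poset over $A$* if $A\subseteq P$ and distinct elements of $A$ lie in distinct connected components of $P$.

**Theorem B (order-completeness).**

1. *Let $A$ be a non-trivial combinatory algebra and $P$ a poset over $A$. Then $A$ embeds in an ordered combinatory algebra satisfying all identities of $A$, and the embedding extends to an order-embedding of $P$.*
2. *Let $\mathcal T$ be a consistent λ-theory and $P$ a poset over its closed term algebra. There is an ordered λ-model whose theory is exactly $\mathcal T$, and in which the interpretation of closed terms extends to an order-embedding of $P$. Abstraction is monotone in this model, and the model is extensional if $\mathcal T$ contains η.*

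Both problems therefore have a negative answer. Moreover, the order can contain any prescribed poset, and every element of $A$ can be given elements strictly above and below it.

A set $\Sigma$ of first-order identities, with symbols of positive arity, is *idempotent* if it implies $f(x,\dots,x)=x$ for every symbol $f$. A combinatory algebra *satisfies* $\Sigma$ if the symbols can be interpreted by elements, acting by iterated application, so that the identities hold.

**Theorem C.** *For idempotent $\Sigma$, the following are equivalent.*

1. *Some non-trivial combinatory algebra satisfies $\Sigma$.*
2. *$\Sigma$ is satisfied by monotone operations on the chain $0<1$.*
3. *Scott's extensional model $D_\infty$ over the two-element lattice satisfies $\Sigma$.*

*In particular, for finite idempotent $\Sigma$, with its symbols read as new constants, consistency with the λβ- or λβη-calculus is decidable.*

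Theorem A contradicts the consistency of the subtractive equations claimed in [3]. Section 3 gives a separate short derivation of their inconsistency. This reopens the question of Honsell and Plotkin, which the last theorem answers. It also shows that the restriction on $P$ in Theorem B cannot be dropped.

**Theorem D.** *There is a set of equations between closed λ-terms that is consistent with the λβ-calculus but holds in no non-trivial connected ordered model. Four of these equations already hold together in no non-trivial ordered model with a least element.*

We use standard facts about the λ-calculus from [2]. Theorem C also uses two results of universal algebra, stated in its proof.

## 2. Fixed points and the shortening of paths

A *clone* on a non-empty set $A$ means here a set $\mathcal C$ of finitary operations on $A$ that contains all projections and all constant operations and is closed under composition. It *has fixed points* if, for every $f(\mathbf x,z)$ in $\mathcal C$, there is $\varphi(\mathbf x)$ in $\mathcal C$ with
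$$\varphi(\mathbf x)=f(\mathbf x,\varphi(\mathbf x))\quad\text{for all }\mathbf x .$$
The tuple $\mathbf x$ may be empty. We assume no relation between the fixed points of different operations.

The polynomial operations of a combinatory algebra form such a clone. Indeed, combinatory completeness gives a polynomial $w(\mathbf x)$ with $w(\mathbf x)\,u=f(\mathbf x,uu)$, and we take $\varphi(\mathbf x)=w(\mathbf x)\,w(\mathbf x)$.

Throughout this section, $\mathcal C$ has fixed points.

**Lemma 1.** *For any $k$-tuple $\mathbf f(\mathbf x,z_1,\dots,z_k)$ of operations in $\mathcal C$, there is a $k$-tuple $\Phi(\mathbf x)$ of operations in $\mathcal C$ with $\Phi(\mathbf x)=\mathbf f(\mathbf x,\Phi(\mathbf x))$.*

*Proof.* This is the usual Bekić elimination. Choose a fixed point $\psi(\mathbf x,z_1,\dots,z_{k-1})$ of $f_k$ in the variable $z_k$. Substitute it for $z_k$ in $f_1,\dots,f_{k-1}$, and solve the resulting system by induction. Then put $\Phi_k=\psi(\mathbf x,\Phi_1,\dots,\Phi_{k-1})$. ∎

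Let $\mathcal C_m$ be the set of $m$-ary operations of $\mathcal C$, and identify elements of $A$ with constant operations. The operations of $\mathcal C$ act on $\mathcal C_m$ by composition. Every identity that holds on $A$ also holds on $\mathcal C_m$.

A binary relation $R$ on $\mathcal C_m$ is *admissible* if it is reflexive and preserved by all operations of $\mathcal C$. Write $R^+=R$, and write $R^-$ for the converse of $R$. For a word $\varepsilon\in\{+,-\}^k$, put
$$R^\varepsilon=R^{\varepsilon_1}\circ\dots\circ R^{\varepsilon_k},\qquad \widehat\varepsilon=(+,\varepsilon_1,+,\varepsilon_2,\dots,+,\varepsilon_k,+).$$
Relations are composed from left to right.

The next lemma is the main step. Its proof uses two nested fixed points to make a path coincide with its own shortening.

**Lemma 2 (collapse lemma).** *Let $a,b\in A$ and $\varepsilon\in\{+,-\}^k$, with $k\ge1$. Suppose that, for every admissible relation $R$ on $\mathcal C_{2k}$,*
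$$(a,b)\in R^{\widehat\varepsilon}\quad\Longrightarrow\quad(a,b)\in R^{\varepsilon}.$$
*Then $a=b$.*

*Proof.* Let $\mathbf x=(x_1,\dots,x_{2k})$ be the projections in $\mathcal C_{2k}$. Put $x_0=a$ and $x_{2k+1}=b$, and define
$$\mathbf p=(x_0,x_2,\dots,x_{2k}),\qquad \mathbf q=(x_1,x_3,\dots,x_{2k+1}).$$
Define $k$-tuples $\mathbf l,\mathbf r$ by
$$(l_j,r_j)=\begin{cases}(x_{2j-1},x_{2j})&\text{if }\varepsilon_j=+,\\ (x_{2j},x_{2j-1})&\text{if }\varepsilon_j=-.\end{cases}$$
The relation
$$R=\bigl\{\bigl(f(\mathbf x,\mathbf p,\mathbf l),\ f(\mathbf x,\mathbf q,\mathbf r)\bigr) : f\in\mathcal C_{4k+1}\bigr\}$$
is reflexive, because $f$ may ignore its last two blocks of arguments. It is preserved by all operations, because $\mathcal C$ is closed under composition. It contains every pair $(p_i,q_i)$ and $(l_j,r_j)$. Thus the path $x_0,x_1,\dots,x_{2k+1}$ shows that $(a,b)\in R^{\widehat\varepsilon}$.

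By hypothesis, there are $h_0=a,h_1,\dots,h_k=b$ in $\mathcal C_{2k}$ and operations $\mathbf f=(f_1,\dots,f_k)$ such that, identically in $\mathbf x$,
$$\bigl(f_j(\mathbf x,\mathbf p,\mathbf l),\ f_j(\mathbf x,\mathbf q,\mathbf r)\bigr)=\begin{cases}(h_{j-1},h_j)&\text{if }\varepsilon_j=+,\\ (h_j,h_{j-1})&\text{if }\varepsilon_j=-.\end{cases}\tag{1}$$

Let $\mathbf u$ be a tuple of $k+1$ new variables. By Lemma 1, choose $\Phi$ with
$$\Phi(\mathbf x,\mathbf u)=\mathbf f(\mathbf x,\mathbf u,\Phi(\mathbf x,\mathbf u)).\tag{2}$$
Now consider the system
$$\mathbf l=\Phi(\mathbf x,\mathbf p),\qquad \mathbf r=\Phi(\mathbf x,\mathbf q).\tag{3}$$
Each of $x_1,\dots,x_{2k}$ occurs exactly once on the left. So Lemma 1, with no parameters, gives a solution in $A^{2k}$. From now on, evaluate everything at this solution.

By (2) and (3),
$$\mathbf l=\mathbf f(\mathbf x,\mathbf p,\mathbf l),\qquad \mathbf r=\mathbf f(\mathbf x,\mathbf q,\mathbf r).$$
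By (1), it follows that $x_{2j-1}=h_{j-1}$ and $x_{2j}=h_j$ for $1\le j\le k$. Therefore
$$\mathbf p=(h_0,h_1,\dots,h_k)=\mathbf q .$$
Now (3) gives $\mathbf l=\mathbf r$. Together, these two equalities of tuples say that $a=x_0=x_1=\dots=x_{2k+1}=b$. ∎

**Corollary 3.** *Let $a,b\in A$ and $N\ge1$. Suppose that, for every symmetric admissible relation $S$ on any $\mathcal C_m$, the existence of an $S$-path from $a$ to $b$ implies $(a,b)\in S^N$. Then $a=b$.*

*Proof.* If $R$ is admissible, then $S=R\circ R^-$ is symmetric and admissible, and it contains both $R$ and $R^-$. Let $\varepsilon$ consist of $N$ copies of $(+,-)$. Then $R^{\widehat\varepsilon}\subseteq S^{4N+1}$ and $R^\varepsilon=S^N$, so Lemma 2 applies. ∎

## 3. Proof of Theorem A

Let $\mathcal C$ be a clone with fixed points on $A$.

**The identities (M$_n$).** We use the classical path-shortening property of these identities [5]. Let $R$ be admissible, and suppose $z_0\,R\,z_1\,R\cdots R\,z_{n+1}$. Then
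$$M_i(z_{i-1},z_i,z_i)\ \ R\ \ M_i(z_i,z_i,z_{i+1})\qquad(1\le i\le n).$$
By (M$_n$), these $n$ edges form a path from $z_0$ to $z_{n+1}$. Thus $R^{n+1}\subseteq R^n$, and hence $R^{2n+1}\subseteq R^n$. Lemma 2, with $\varepsilon$ consisting of $n$ plus signs, gives $a=b$ for all $a,b\in A$.

**The identities (S$_n$).** Let $S$ be symmetric and admissible, and let $0=z_0,z_1,\dots,z_{2^n}$ be an $S$-path. Put
$$u_0=0,\qquad u_i=H_i(0,z_{2^i})\quad(1\le i\le n).$$
By (S$_n$), we have $u_n=z_{2^n}$ and $u_{i-1}=H_i(z_{2^{i-1}},z_{2^{i-1}})$. The elements
$$H_i(z_t,z_{2^i-t}),\qquad 0\le t\le 2^{i-1},$$
therefore form an $S$-path of length $2^{i-1}$ between $u_i$ and $u_{i-1}$. Concatenating these paths joins $0$ to $z_{2^n}$ in $2^n-1$ steps.

By applying this repeatedly to initial segments, we can shorten every longer $S$-path starting at $0$ to length $2^n-1$. Corollary 3 gives $0=b$ for all $b\in A$. ∎

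### The subtractive equations

Since the case (S$_1$) conflicts with [3], here is an independent verification. Suppose $s(x,x)=0$ and $s(x,0)=x$ hold identically. Choose a polynomial $\varphi$ with
$$\varphi(p,q)=s\bigl(p,\,s(q,\varphi(p,q))\bigr).$$
In the λ-calculus one may take $\varphi(p,q)=Y(\lambda z.\,s(p,s(q,z)))$. Let $c$ be arbitrary.

* Choose $q$ with $q=\varphi(c,q)$. Then $q=s(c,s(q,q))=s(c,0)=c$. Hence $\varphi(c,c)=c$.
* Choose $p$ with $p=s(c,\varphi(p,c))$. Then $\varphi(p,c)=s(p,p)=0$, so $p=s(c,0)=c$. Hence $\varphi(c,c)=0$.

Thus $c=0$ for every $c$.

## 4. Ordered models

Let $A$ be a non-trivial combinatory algebra. Write $A[x]$ for the combinatory algebra of unary polynomial functions on $A$, with pointwise application. Here $x$ denotes the identity function.

**Lemma 4.** *Let $P$ be a poset over $A$. Let $F$ be a combinatory algebra with $A\subseteq P\subseteq F$ and with $A$ as a subalgebra. Suppose that every map $P\to A[x]$ fixing $A$ extends to a homomorphism $F\to A[x]$. Let $\preceq$ be the reflexive transitive closure of*
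$$\{(Gp,Gq): G\in F,\ p\le q\text{ in }P\}.$$
*Then application is monotone for $\preceq$, and the restriction of $\preceq$ to $P$ is $\le$.*

*Proof.* The maps $z\mapsto (Gz)H$ and $z\mapsto H(Gz)$ are represented by elements of $F$, which gives monotonicity. Taking $G=I$ shows that $p\le q$ implies $p\preceq q$.

Conversely, suppose that $p,q\in P$ satisfy $p\preceq q$ and $p\not\le q$. Choose a map $\pi:P\to A$ that fixes $A$ and is constant on each component.

If $p$ and $q$ lie in different components, we can arrange $\pi(p)\ne\pi(q)$. But a homomorphism extending $\pi$ identifies all $\preceq$-related elements, a contradiction.

So $p$ and $q$ lie in one component $Q$. Put $0=\pi(p)$ and $U=\{u\in Q:p\le u\}$. Then $p\in U$ and $q\in Q\setminus U$. At least one of these two sets is disjoint from $A$. Let $\theta$ send one such set to $x$ and agree with $\pi$ elsewhere, and extend $\theta$ to a homomorphism $F\to A[x]$.

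We have $\{\theta p,\theta q\}=\{0,x\}$. Whenever $u\le v$ in $P$, either $\theta u=\theta v$ or $(\theta u,\theta v)=(\theta q,\theta p)$. Apply $\theta$ to a chain witnessing $p\preceq q$, delete the trivial steps, and reverse the chain if $\theta p=x$. This yields $G_1,\dots,G_n\in A[x]$ with
$$0=G_1x,\qquad G_i0=G_{i+1}x\quad(1\le i<n),\qquad G_n0=x .$$
Here $n\ge1$, because $0\neq x$. The polynomial operations $H_i(y,z)=G_i(z)\,y$ on $A$ satisfy (S$_n$). This contradicts Theorem A. ∎

**Proof of Theorem B.** In both parts we apply Lemma 4, and take the quotient of $F$ by the congruence ${\sim}={\preceq}\cap{\succeq}$. The quotient is an ordered combinatory algebra in which $P$ is order-embedded. In particular, $A$ embeds in it.

(1) Let $F$ be the algebra of polynomial functions on $A$ in variables indexed by $P\setminus A$. Substitution gives the required homomorphisms. Since $F$ is a subalgebra of a power of $A$, its quotient satisfies all identities of $A$.

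(2) Let $A$ be the closed term algebra of $\mathcal T$. Add the elements of $P\setminus A$ to the λ-calculus as constants, and extend $\mathcal T$ by treating them as further variables that are never bound. Let $F$ be the resulting open term algebra. The required homomorphisms substitute the prescribed values for the constants, and $I$ for the free variables.

The preorder $\preceq$ is preserved by substitution for variables, because the elements of $P$ are closed. It is preserved by abstraction, because
$$\lambda y.Gp=(\lambda zy.Gz)\,p\qquad(z\text{ fresh}).$$
Hence $\sim$ is a λ-theory in the extended language. The quotient $F/{\sim}$ is its open term model, so it is a λ-model [2, §5.2]. It is extensional if $\mathcal T$ contains η. Since $A$ embeds in it, its theory is exactly $\mathcal T$.

Finally, suppose $Mc\preceq Nc$ for all $c\in F$. Taking $c$ to be a fresh variable $y$ gives $\lambda y.My\preceq\lambda y.Ny$. This is monotonicity of abstraction. ∎

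We can now answer the opening question for languages of the kind studied in [1].

**Corollary 5.** *Let $L$ be an untyped or simply typed language, given by a binding signature and unconditional reduction rules that are schematic in their metavariables. Suppose $L$ includes application, abstraction and β. In the typed case, suppose it also includes $\mathrm{Fix}\,f\to f(\mathrm{Fix}\,f)$ at every type. Let $\sigma$ be a type at which two distinct variables are not convertible.*

*Adjoin new constants $u,v$ of type $\sigma$ and the rule $u\to v$. Then $v$ does not reduce to $u$, even if all rules of $L$ may be used in both directions.*

*Proof.* Let $A$ be the set of open $L$-terms of type $\sigma$, modulo conversion. Substitution into terms defines a clone on $A$. It has fixed points, given by $\mathrm{Fix}(\lambda z.t)$ or, in the untyped case, $Y(\lambda z.t)$.

A reduction from $v$ to $u$ must use the new rule, say $n\geq1$ times. Marking the rewritten occurrences gives terms $t_i(u,z,v)$ and $L$-conversions
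$$v=t_1(u,u,v),\qquad t_i(u,v,v)=t_{i+1}(u,u,v),\qquad t_n(u,v,v)=u .$$
The constants $u,v$ do not occur in the rules of $L$, so they can be replaced by variables. Then $M_i=t_{n+1-i}$ satisfy (M$_n$), contradicting Theorem A. ∎

## 5. Proof of Theorem C

We use two published results.

* A variety is congruence $(n+1)$-permutable if and only if it has terms satisfying (M$_n$) (Hagemann and Mitschke [5]).
* An idempotent variety is not congruence $m$-permutable for any $m$ if and only if it is interpretable in distributive lattices (Valeriote and Willard [12]). Interpretability means that its symbols can be replaced by lattice terms so that its identities hold in all distributive lattices.

(1)⇒(2). By Theorem A, the variety defined by $\Sigma$ has no terms satisfying any (M$_n$). It is therefore interpretable in distributive lattices. Lattice terms define monotone operations on $0<1$.

(2)⇒(3). Every idempotent monotone operation on $0<1$ is given by a lattice term. Every lattice identity true in $0<1$ holds in all distributive lattices. So $\Sigma$ is satisfied by lattice terms in every distributive lattice.

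In Scott's construction [10], $D_0=\{0<1\}$ and $D_{m+1}$ is the lattice of monotone self-maps of $D_m$. These are finite distributive lattices. With $i_m$ the usual embeddings, the projections
$$j_0(f)=f(0),\qquad j_{m+1}(f)=j_m\circ f\circ i_m$$
preserve binary meets and joins. Thus the inverse limit $D_\infty$ is a distributive lattice whose operations are computed coordinatewise and are continuous. Every continuous operation on $D_\infty$ is represented by an element, so $D_\infty$ satisfies $\Sigma$.

(3)⇒(1) is immediate. For finite $\Sigma$, condition (2) is a finite check. ∎

## 6. Proof of Theorem D

In this section, $=$ between terms means β-conversion and $\equiv$ means syntactic identity. Let
$$\Omega\equiv(\lambda x.xx)(\lambda x.xx),\qquad K_0\equiv\lambda xy.x,\qquad K_1\equiv\lambda xy.y .$$
Choose pairwise distinct Church numerals $U$ and $U_{r,i}$, for $r\ge1$ and $1\le i\le2^r$. Call them *tags*. Define
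$$e(M,N)=\Omega\,U\,M\,N,\qquad g_{r,i}(M)=\Omega\,U_{r,i}\,M\,I,$$
$$w_1=e(K_0,K_1),\qquad w_{r+1}=e(w_r,\Omega).$$
The axioms, written with $\doteq$, are
$$\lambda x.e(x,x)\doteq\lambda x.\Omega \tag{E}$$
and, for each $r\geq 1$,
$$K_0\doteq g_{r,1}(\Omega),\qquad g_{r,i}(w_r)\doteq g_{r,i+1}(\Omega)\ \ (1\le i<2^r),\qquad g_{r,2^r}(w_r)\doteq K_1. \tag{G$_r$}$$
The four equations in the statement of the theorem are (E) and (G$_1$).

### 6.1 Ordered models of the axioms

Consider an ordered model of (E). If $\Omega\le w_r$ and (G$_r$) holds, then $K_0\le K_1$. It follows that $a=K_0ab\le K_1ab=b$ for all $a,b$, so the model is trivial.

Write $a\,S\,b$ if $a$ and $b$ have a common lower bound $c$. In that case $\Omega=e(c,c)\le e(a,b)$. A least element therefore gives $\Omega\le w_1$, and (G$_1$) makes the model trivial.

The relation $S$ is reflexive, symmetric and preserved by application. If $a\,S^{2N}\,b$, moving both arguments of $e$ to the midpoint of the path gives $e(a,b)\,S^N\,\Omega$.

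In a connected model, $K_0\,S^{2^r}K_1$ for some $r\ge1$. Halving $r$ times gives $w_r\,S\,\Omega$. Hence $\Omega\le w_{r+1}$, and (G$_{r+1}$) makes the model trivial.

### 6.2 Consistency

We measure a proof by its number of axiom steps, an idea that goes back to Jacopini [7].

Write $C[u]$ for the result of substituting $u$ for a distinguished variable $z$ in a term $C$. Two terms are *adjacent* if they are convertible to $C[u]$ and $C[v]$, where $(u,v)$ is an axiom read in either direction. Let $d$ be the resulting graph distance on β-classes. Contexts do not increase $d$. Two terms are provably equal from the axioms exactly when their distance is finite.

A *zero term* is a term not convertible to an abstraction. We use two standard consequences of standardization and confluence.

**(F1)** If $M$ is convertible to a variable or to an abstraction, weak head reduction takes $M$ to that variable or to an abstraction, respectively. If $M=XN_1\cdots N_q$ with $X$ a zero term, weak head reduction takes $M$ to a term $X'N_1'\cdots N_q'$ with $X'=X$ and $N_i'=N_i$.

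**(F2)** If $X$ is a zero term, so is $XN_1\cdots N_q$, and for $q\geq1$ this term is not convertible to a variable. If moreover $XN_1\cdots N_q=\Omega V_1\cdots V_p$, then $q\le p$, $X=\Omega V_1\cdots V_{p-q}$ and $N_i=V_{p-q+i}$.

Indeed, every reduct of $XN_1\cdots N_q$ is obtained by reducing its displayed components separately, which gives (F2) by confluence. For (F1), factor a reduction to a common reduct into weak head steps followed by internal steps. Internal steps preserve the application spine.

Call a term *inert* if it is a zero term and is not convertible to any $\Omega V_1$ or $\Omega V_1V_2$. In particular, $\Omega$ is inert.

**Suppose that the axioms are inconsistent.** Then all distances are finite. Let $x,y$ be distinct variables, and let $\kappa$ be the least distance from $\Omega$ to a non-inert term. Put
$$\Delta=d(x,y),\qquad m_r=d(\Omega,w_r),\qquad B=\min\bigl(\{\Delta,\kappa\}\cup\{2^rm_r:r\ge1\}\bigr).$$
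All these numbers are positive. Any two distinct tags have distance at least $\Delta$, since a suitable context sends them to $x$ and $y$. Likewise $d(K_0,K_1)\ge\Delta$. We shall show that none of the candidates can attain the minimum $B$.

**Steps.** Given a decomposition $s=XN_1\cdots N_q$, we distinguish two kinds of step.

* An *inner step* leads to $X'N_1'\cdots N_q'$. Here, for a single oriented axiom $(u,v)$ and some terms $C_i$, we have $(X,X')=(C_0[u],C_0[v])$ and $(N_i,N_i')=(C_i[u],C_i[v])$.
* An *outer step* requires $X=\Omega$ and $q\ge3$. It leads to $L'N_4'\cdots N_q'$, with $N_4',\dots,N_q'$ as above. The pair $(\Omega N_1N_2N_3,\,L')$ is either $(e(Q,Q),\Omega)$ for some $Q$, or an axiom of some (G$_r$) read in either direction.

**Weights.** The following numbers measure the position of $g_{r,i}(M)$ between $K_0$ and $K_1$:
$$\pi_0^{r,i}(M)=(i-1)m_r+\min\{m_r,d(\Omega,M)\},\qquad \pi_1^{r,i}(M)=2^rm_r-\pi_0^{r,i}(M).$$
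For $j\in\{0,1\}$, define the weight
$$\rho_j(X,T,M)=\min_{r,i}\ \max\{d(\Omega,X),\ d(U_{r,i},T),\ \pi_j^{r,i}(M)\}.$$
It has three immediate properties.

* It changes by at most one when each argument is replaced by an adjacent term.
* We have $\rho_j(\Omega,U_{r,i},M)\le\pi_j^{r,i}(M)$.
* If $T$ is a tag and $\rho_j(\Omega,T,M)<B$, then $T=U_{r,i}$ for some $r,i$, and the weight equals $\pi_j^{r,i}(M)$.

**Lemma 6.** *Fix $t\in\{\Omega,y\}$ and write $D(s)=d(s,t)$. Suppose $D(s)=k\le B$.*

**(i)** *If $k\ge1$, then the following hold.*

* *The term $s$ is not convertible to a variable.*
* *If $s$ is convertible to an abstraction, some abstraction $s'$ has $D(s')=k-1$.*
* *If $s=XN_1\cdots N_q$ with $X$ inert, an inner or outer step leads to a term $s'$ with $D(s')=k-1$.*

**(ii)** *If $s=X\,T\,M\,N\,\vec P$ and $\rho_j(X,T,M)+k<B$, then $D(K_j\vec P)\le k$.*

*Proof.* We use induction on $k$. Under the hypothesis of (ii), $X$ is inert, since $d(\Omega,X)<B\le\kappa$. So (ii) is vacuous for $k=0$, by (F2). Let $k\ge1$.

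*Proof of (i).* Choose $C$ and an oriented axiom $(u,v)$ with
$$C[u]=s,\qquad D(C[v])=k-1.\tag{4}$$
In each of the three cases, (F1) gives a finite weak head reduction of $C[u]$ that exposes the relevant shape. We simulate this reduction on $C$, which preserves (4). The simulation can be obstructed only when $C\equiv z\vec Q$.

Suppose that $C\equiv z\vec Q$ and $u\equiv K_j$. Then $v$ is $g_{r,1}(\Omega)$ if $j=0$, or $g_{r,2^r}(w_r)$ if $j=1$, for some $r$. The corresponding weight $\rho_j$ is zero. Applying (ii) at $k-1$ to $C[v]$ gives
$$D(K_j\,\vec Q[v])\le k-1.$$
Equality holds, because this term is adjacent to $s$. We may therefore replace $C$ by $K_j\vec Q$. This preserves (4) and leaves $C[u]$ syntactically unchanged. The head of $C$ is no longer $z$, so the simulation continues.

Since the simulated reduction is finite, we reach one of two situations.

*First situation: $C[u]$ has the required shape, and the head of $C$ is not $z$.* Then $C$ has the same application spine as $C[u]$. In the variable case, $C[v]=s$, contradicting (4). In the abstraction case, $C[v]$ is an abstraction. In the third case, passing to $C[v]$ is an inner step.

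*Second situation: $C\equiv z\vec Q$, and $u$ is neither $K_0$ nor $K_1$.* If the axiom is (E) and $\vec Q$ is empty, both $s$ and $C[v]$ are abstractions, as required.

Otherwise write $C\equiv L\vec Q'$, where $L\equiv zQ_1$ for the axiom (E), and $L\equiv z$ for the other axioms. Then $L[u]$ is convertible to $\Omega$ or to a term $\Omega V_1V_2V_3$. So $s$ is convertible neither to a variable nor to an abstraction, and we are in the third case.

By (F2) and inertness, $X$ is $\Omega$ applied either to none or to at least three of the initial arguments of $s$. If $X$ includes all of $L[u]$, passing to $C[v]$ is an inner step. The only other possibility is $X=\Omega$ and $L[u]=\Omega N_1N_2N_3$, and then the step is outer.

*Proof of (ii).* Take the step supplied by (i), and let $\vec P'$ be the new trailing arguments. The terms $K_j\vec P$ and $K_j\vec P'$ are adjacent. It therefore suffices to prove $D(K_j\vec P')\le k-1$.

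If the step is inner, the weight increases by at most one, and (ii) at $k-1$ applies.

If the step is outer, then $X=\Omega$ and $T$ is a tag. Thus $T=U_{r,i}$ for some $r,i$, the weight equals $\pi_j^{r,i}(M)$, and the step uses an axiom of (G$_r$). There are two possibilities.

* The step leads to another $g$-term. Since $\pi_0^{r,h}(w_r)=\pi_0^{r,h+1}(\Omega)$ for $1\le h<2^r$, the weight does not increase. So (ii) at $k-1$ applies.
* The step leads to $K_{j'}\vec P'$. Then $\pi_{j'}^{r,i}(M)=0$, so $\pi_{1-j'}^{r,i}(M)=2^rm_r\ge B$. Hence $j=j'$, and $D(K_j\vec P')=k-1$. ∎

We now exclude each possible value of $B$.

**Step 1: $\Delta>B$.** Otherwise, Lemma 6(i) with $t=y$ and $s=x$ gives a contradiction.

From now on, take $t=\Omega$.

**Step 2: $\kappa>B$.** No abstraction has $D\le B$, since repeated use of (i) would make $\Omega$ convertible to an abstraction.

Suppose $D(\Omega\vec V)=k\le B$, where $\vec V$ has one or two entries. Every step supplied by (i) is then inner. After $a$ steps we have a term $X_a\vec V_a$ with $D(X_a)\le a$. While $a<k$, the term $X_a$ is inert, so we can continue. After $k$ steps, $X_k\vec V_k=\Omega$. But $X_k$ is a zero term, because $D(X_k)\le B$. This contradicts (F2).

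**Step 3: the remaining case.** By Steps 1 and 2, $B=2^rm_r$ for some $r$. We claim that
$$D(e(M,N))=k\le B\quad\Longrightarrow\quad d(M,N)\le2k.\tag{5}$$

Follow the steps supplied by (i), starting from $\Omega\,U\,M\,N$. After $a\le k$ inner steps, we have a term $X\,T\,M'N'$ whose four components are within distance $a$ of $\Omega,U,M,N$, respectively. By Step 2, $X$ is inert. By (F2), this term is not convertible to $\Omega$.

An outer step must therefore occur after some number $a<k$ of inner steps. At that point $T$ is a tag with $d(U,T)<\Delta$, so $T=U$. Hence the outer step uses (E), and $M'=N'$. Thus $d(M,N)\le2a$, which proves (5).

Apply (5) successively to $w_r,w_{r-1},\dots,w_1$. This gives $D(w_i)\le2^{r-i}m_r$ for $1\le i\le r$, and finally
$$\Delta\le d(K_0,K_1)\le2^rm_r=B .$$
This contradicts Step 1. The axioms are therefore consistent, and Theorem D is proved. ∎

**Remark.** The number $2^r$ in (G$_r$) is an exact threshold. Suppose it is replaced by a positive integer $\ell<2^r$. For any symmetric admissible relation, a path of length $N$ from $K_0$ to $K_1$ yields, by halving, a path of length $\lceil N/2^r\rceil$ from $\Omega$ to $w_r$. This in turn yields a path of length $\ell\lceil N/2^r\rceil$ from $K_0$ to $K_1$, which is shorter for all large $N$. By Corollary 3, the modified axioms are inconsistent.

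Theorem D concerns λβ. I do not claim that its axioms are consistent with η.

## References

1. B. Ahrens, *Initial semantics for reduction rules*, Logical Methods in Computer Science 15(1:28), 2019. arXiv:1212.5668.
2. H. P. Barendregt, *The Lambda Calculus: Its Syntax and Semantics*, revised edition, North-Holland, 1984.
3. A. Carraro and A. Salibra, *Ordered models of the lambda calculus*, Logical Methods in Computer Science 9(4:21), 2013. arXiv:1311.1916.
4. J. Endrullis, D. Hendriks, J. W. Klop and A. Polonsky, *Discriminating lambda-terms using clocked Böhm trees*, Logical Methods in Computer Science 10(2), 2014. arXiv:1212.0401.
5. J. Hagemann and A. Mitschke, *On n-permutable congruences*, Algebra Universalis 3 (1973), 8–12.
6. F. Honsell and G. D. Plotkin, *On the completeness of order-theoretic models of the λ-calculus*, Information and Computation 207 (2009), 583–594.
7. G. Jacopini, *A condition for identifying two elements of whatever model of combinatory logic*, in λ-Calculus and Computer Science Theory, LNCS 37, 1975.
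8. G. D. Plotkin, *On a question of H. Friedman*, Information and Computation 126 (1996), 74–77.
9. A. Salibra, *Topological incompleteness and order incompleteness of the lambda calculus*, ACM Transactions on Computational Logic 4 (2003), 379–401.
10. D. S. Scott, *Continuous lattices*, in Toposes, Algebraic Geometry and Logic, Lecture Notes in Mathematics 274, 1972.
11. P. Selinger, *Order-incompleteness and finite lambda reduction models*, Theoretical Computer Science 309 (2003), 43–63. Extended abstract in LICS 1996.
12. M. Valeriote and R. Willard, *Idempotent n-permutable varieties*, Bulletin of the London Mathematical Society 46 (2014), 870–880.
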